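\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\newcommand{\step}[2]{\par\medbreak\noindent\textbf{Step #1.} \emph{#2}\ }

\begin{document}

\title{Bounded elementary generation of $\SL_2$: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO_S$ be a ring of $S$-integers with $|S|\ge 2$ in a number field or a
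global function field. Kunyavski\u{\i}, Morris and Rapinchuk showed that seven
elementary factors suffice to express any element of $\SL_2(\cO_S)$. We give a
short proof of their theorem that uses neither power residue symbols nor known
cases of Artin's primitive root conjecture. The proof yields six factors, which
is the best possible uniform bound.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{S:Intro}

Let $K$ be a global field, that is, a finite extension of $\Q$ or of $\F_p(T)$.
Fix a finite set $S$ of valuations of $K$ that includes all the archimedean
ones, and let
\[
\cO_S=\{\,a\in K \mid v(a)\ge 0 \text{ for every valuation } v\notin S\,\}
\]
be the ring of $S$-integers. We write $U^+$ and $U^-$ for the groups of upper
and lower unitriangular matrices in $\SL_2(\cO_S)$; their elements are the
\emph{elementary matrices}. Kunyavski\u{\i}, Morris and Rapinchuk
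\cite[Theorem~1.1]{KMR} recently showed that when $|S|\ge2$, seven elementary
factors are enough to express any element of $\SL_2(\cO_S)$. Our purpose is to
give a short proof of this theorem. The argument also saves one factor.

\begin{thm}\label{T:1}
If\/ $|S|\ge 2$, then each element of\/ $\SL_2(\cO_S)$ can be written as a
product of at most\/ $6$ elementary matrices.
\end{thm}

The hypothesis guarantees that $\cO_S$ has a unit of infinite order, and it
cannot be dropped \cite[\S3]{KMR}. It was left open in \cite{KMR} whether the
best uniform bound is $5$, $6$ or $7$. The following complement, which is not
used in the proof of Theorem~\ref{T:1}, shows that it is $6$.

\begin{thm}\label{T:2}
Let\/ $|S|\ge2$. Five elementary factors suffice for all elements of\/
$\SL_2(\cO_S)$ if and only if $S$ contains a valuation that is not complex.
\end{thm}

Let us recall the earlier work; a fuller history can be found in \cite{KMR}.
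For number fields, Cooke and Weinberger \cite{CW} obtained the bound $9$ from a
variant of Artin's primitive root conjecture, and hence under the Generalized
Riemann Hypothesis (GRH). Carter, Keller and Paige (see \cite{Mor}) removed GRH
but gave no explicit bound, and Vsemirnov \cite{Vs} proved the bound $5$ for
$\Z[1/p]$. Morgan, Rapinchuk and Sury \cite{MRS} then reached $9$
unconditionally for all number fields. Jordan and Zaytman \cite{JZ} lowered this
to $8$ when $S$ contains a real or a nonarchimedean valuation. Under GRH they
obtained $5$ and $6$, respectively, in these two cases, and $7$ in general. For
function fields, Queen \cite{Q} proved the bound $5$ when $S$ contains a point
of degree one.

The proof of the bound $7$ in \cite{KMR} has two halves, both of which involve
calculations with power residue symbols. In positive characteristic it rests on
Lenstra's extension \cite{Len} of the theorem of Bilharz \cite{Bil} on Artin's
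conjecture. In characteristic zero, where the authors credit the result to
A.~Morgan, it refines \cite{MRS} and imports several results from that paper.
These include the analysis of the abelian subfields of the radical extensions
generated by a fundamental unit.

None of these ingredients enters our proof of Theorem~\ref{T:1}. Its arithmetic
input consists of the approximation theorems, the existence of ray class fields,
and the equidistribution of primes in \emph{abelian} extensions. Two
observations make this possible. First, to find a prime in a given ray class
modulo which a given element $c$ is an $N$-th power, we look among the primes of
$K(\sqrt[N]{c})$. For suitable $c$, Eisenstein's criterion shows that all ray
classes are still represented there, and the primes that we must avoid are so
few that a crude count disposes of them. This scheme works in every
characteristic. Second, in characteristic zero we use the unit only
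$\fq$-adically, at a single prime $\fq$ chosen at the start. Nothing has to be
known about its order modulo any prime.

Several ideas are borrowed. The use of $\Q$-split primes, the openness of the
closure of the group generated by a unit at such a prime, and the replacement of
a prime element $q$ by a power $q^m$ in the same residue class all come from
\cite{MRS} and \cite{KMR}. Choosing a second prime so as to control the common
factors of two multiplicative orders is an older device, cf.\ \cite{BMS,CK}.
Prescribing the value $1$, or a negative sign, at one valuation in $S$ appears
in \cite[\S2]{JZ}. Proposition~\ref{P:p} is a statement of Artin type, in the
spirit of \cite{Bil,Len}, which we prove directly; for earlier treatments of
such questions one degree at a time, see \cite{PS,KM}. The invariant behind the
lower bound in Theorem~\ref{T:2} is the symbol of Kubota \cite{Kub} and
Bass--Milnor--Serre \cite{BMS}.

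The paper is arranged as follows. Section~\ref{S:prelim} collects the standard
facts that we quote, together with three simple lemmas. Section~\ref{S:Opt},
on which nothing else depends, proves the ``only if'' part of
Theorem~\ref{T:2}. Theorem~\ref{T:1} is proved for function fields in
Section~\ref{S:p} and for number fields in Subsections \ref{SS:main0}
and~\ref{SS:prop0}. Subsection~\ref{SS:five} finishes the proof of
Theorem~\ref{T:2}.

\section{Notations and preliminary facts}\label{S:prelim}

\subsection{Notations}
From now on $|S|\ge2$, and $u\in\cO_S^\times$ is a fixed unit of infinite order.
Nonarchimedean valuations have value group $\Z$ and are also called
\emph{primes}. The primes of $K$ outside $S$ are identified with the nonzero
prime ideals of $\cO_S$, and a generator of such an ideal is a \emph{prime
element}. The completion at $v$ is $K_v$, and its valuation ring is $\cO_v$. If
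$E/L$ is an abelian extension and $\fP$ is a prime of $L$ unramified in $E$,
then $(\fP,E/L)$ is its Frobenius automorphism. As in \cite{MRS}, a prime of a
number field is \emph{$\Q$-split} if the completion at this prime is $\Q_p$ for
some $p>2$.

\subsection{Products of five elementary matrices}
Our factorizations come from the following five-factor analog of
\cite[Lemma~3.2]{KMR}.

\begin{lemma}\label{L:five}
A matrix $A\in\SL_2(\cO_S)$ with first row $(a,b)$ lies in
$U^-U^+U^-U^+U^-$ if and only if there are $a',b'\in\cO_S$ such that
\begin{equation}\label{E:cong}
a'\equiv a \pmod{b},\qquad b'\equiv b\pmod{a'},\qquad a'\equiv 1\pmod{b'}.
\end{equation}
\end{lemma}

\begin{proof}
The group $U^-$ consists of all matrices in $\SL_2(\cO_S)$ with first row
$(1,0)$, so $U^-U^+$ consists of those whose upper left entry is $1$. The
congruences \eqref{E:cong} say exactly that the moves
\[
(a,b)\to(a',b)\to(a',b')\to(1,b')
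\]
can be realized by right multiplication by elements of $U^-$, $U^+$ and $U^-$,
in this order. Hence they are solvable if and only if $A\,U^-U^+U^-$ meets
$U^-U^+$.
\end{proof}

If $a=0$ then $b$ is a unit and we can take $a'=b'=1$. If $b=0$ then $a$ is a
unit and we can take $a'=a$, $b'=1$. So \emph{in proving the upper bounds we may
assume that $ab\ne0$.}

\subsection{Standard facts about primes}\label{SS:facts}
We will use the following results.

\medskip\noindent
(i) \emph{Ray class fields} \cite[Chs.~VII, VIII]{AT}. For each nonzero ideal
$\fm$ of $\cO_S$ there is a finite abelian extension $H_\fm/K$ with these
properties. The valuations in $S$ split completely in $H_\fm$, and the primes of
$\cO_S$ not dividing $\fm$ are unramified in $H_\fm$. For each $x\in\cO_S$ prime
to $\fm$ there is $\tau_x\in\Gal(H_\fm/K)$ such that every prime $\fp\nmid\fm$
of $\cO_S$ with $(\fp,H_\fm/K)=\tau_x$ has a generator
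$\pi\equiv x\pmod{\fm}$. (The Artin map identifies $\Gal(H_\fm/K)$ with the ray
class group of $\cO_S$ modulo $\fm$, and $\tau_x$ is the class of $x$.)

\medskip\noindent
(ii) \emph{Equidistribution in number fields} \cite[Ch.~VII, \S13]{Neu}. If
$E/L$ is a finite abelian extension of number fields and $\sigma\in\Gal(E/L)$,
then the primes $\fP$ of $L$ with $(\fP,E/L)=\sigma$ have Dirichlet density
$1/[E:L]$. The primes of $L$ that are not $\Q$-split have density zero.

\medskip\noindent
(iii) \emph{Equidistribution in function fields}
\cite[Proposition~6.4.8]{FJ}. Let $E/L$ be a finite abelian extension of global
function fields, and let $\F_r$ and $\F_{r^g}$ be the fields of constants of $L$
and $E$. Suppose that $\sigma\in\Gal(E/L)$ acts on $\F_{r^g}$ by
$z\mapsto z^{r^\delta}$. As $n\to\infty$ with $n\equiv\delta\pmod g$, the number
of primes $\fP$ of $L$ of degree $n$ with $(\fP,E/L)=\sigma$ is asymptotic to
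\[
\frac{g}{[E:L]}\cdot\frac{r^n}{n}.
\]
(The reference also gives an error term, based on Weil's theorem, which we do
not need.)

\medskip\noindent
(iv) \emph{Dirichlet's theorem.} Let $K$ be a number field, let $\fm$ and $x$ be
as in (i), and let $T$ be a finite set of noncomplex valuations, none of which
is a prime divisor of $\fm$. For $v\in T$, let $W_v\subset K_v^\times$ be a
nonempty open set, which is contained in $\cO_v^\times$ if $v\notin S$, and is
one of the two components of $K_v^\times$ if $v$ is real. Then infinitely many
$\Q$-split primes of $\cO_S$ have a generator $q$ such that
$q\equiv x\pmod{\fm}$ and $q\in W_v$ for all $v\in T$.

\medskip
To obtain (iv) from the usual form of the theorem, add the prime divisors $v$ of
$\fm$ to $T$, with $W_v=x+\fm\cO_v$. By weak approximation, some $z\in K^\times$
lies in every $W_v$. Let $\fa$ be the part prime to $T$ of the fractional ideal
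generated by $z$ over the ring of integers $\cO_K$. The primes in any narrow ray
class have positive density. So there are infinitely many $\Q$-split primes of
$\cO_K$ outside $S$ of the form $z'\fa$, with $z'$ totally positive and as close
to $1$ as we wish at the nonarchimedean $v\in T$. Now take $q=zz'$.

\subsection{Radical extensions}

\begin{lemma}\label{L:Eis}
Let $E/K$ be a finite separable extension, let $v$ be a prime of $K$ unramified
in $E$, and let $c\in K^\times$.
\begin{enumerate}
\item[(a)] If $v(c)=1$, then $X^N-c$ is irreducible over $E$ for every $N\ge1$.
\item[(b)] If $v(c-1)=1$, then $X^N-c$ is irreducible over $E$ whenever $N$ is a
power of the residue characteristic of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
At any prime of $E$ above $v$, Eisenstein's criterion applies to $X^N-c$ in case
(a), and to $(1+X)^N-c$ in case (b).
\end{proof}

\begin{lemma}\label{L:rad}
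Let $H=H_\fm$ and $\tau_x$ be as in \textup{(i)}, and let $c\in K^\times$.
Suppose that $X^N-c$ is separable and irreducible over $H$, and let $L=K(y)$
with $y^N=c$. Then $HL/L$ is abelian of degree $[H:K]$, and $\tau_x$ extends to
an element $\sigma\in\Gal(HL/L)$.

Furthermore, let $\fP$ be a prime of $L$ above a prime $\fp\nmid\fm$ of $\cO_S$
at which $c$ is a unit. If $(\fP,HL/L)=\sigma$, and if $\fP$ and $\fp$ have the
same residue field, then $\fp$ has a generator $\pi\equiv x\pmod{\fm}$, and $c$
is an $N$-th power modulo $\fp$.
\end{lemma}

\begin{proof}
Since $[HL:H]=N=[L:K]$, we have $[HL:L]=[H:K]$. So the restriction map
$\Gal(HL/L)\to\Gal(H/K)$ is an isomorphism. When the residue fields coincide, it
takes $(\fP,HL/L)$ to $(\fp,H/K)$, and (i) provides $\pi$. The residue of $y$
modulo $\fP$ is an $N$-th root of $c$ in $\cO_S/\fp$.
\end{proof}

\section{On optimality of Theorem \ref{T:1}}\label{S:Opt}

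If all valuations in $S$ are complex, then $\cO_S$ is the ring of integers of a
totally imaginary number field. In this case quadratic reciprocity obstructs the
congruences \eqref{E:cong}.

\begin{prop}\label{P:six}
If all valuations in $S$ are complex, then some matrix in\/ $\SL_2(\cO_S)$ is
not a product of five elementary matrices.
\end{prop}

\begin{proof}
For relatively prime $x,y\in\cO_S$ with $x\equiv1\pmod 8$, consider the Jacobi
symbol $\bigl(\frac yx\bigr)=\prod_{\fp\mid x}\bigl(\frac
y\fp\bigr)^{v_\fp(x)}$. It is multiplicative in $y$ and depends only on $y$
modulo $x$. Since $x$ is a square in all dyadic and archimedean completions, the
product formula for the quadratic Hilbert symbol \cite[Ch.~VI, \S8]{Neu} gives
\[
\Bigl(\frac yx\Bigr)=\prod_{\fp\mid y,\ \fp\nmid2}
\Bigl(\frac x\fp\Bigr)^{v_\fp(y)}\qquad\text{for } y\ne0.
\]
Consequently
\begin{equation}\label{E:Jac}
\Bigl(\frac yx\Bigr)=\Bigl(\frac y{x'}\Bigr)\quad\text{if}\quad
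x\equiv x'\equiv1\pmod 8\quad\text{and}\quad x\equiv x'\pmod y,
\end{equation}
the case $y=0$ being trivial. In particular, $\bigl(\frac{-1}x\bigr)=1$.

Take a prime element $a\equiv1\pmod 8$. Choose $b,c\in8\cO_S$ so that $b$ is a
nonsquare modulo $a$ and $bc\equiv-1\pmod a$. Then
$\bigl(\frac ba\bigr)=\bigl(\frac ca\bigr)=-1$, and
\[
A=\begin{pmatrix}a&b\\ c&(1+bc)/a\end{pmatrix}\in\SL_2(\cO_S).
\]
If $a',b'$ satisfied \eqref{E:cong}, we would have $a'\equiv1\pmod8$, and
\eqref{E:Jac} would yield
\[
-1=\Bigl(\frac ba\Bigr)=\Bigl(\frac b{a'}\Bigr)=\Bigl(\frac{b'}{a'}\Bigr)
=\Bigl(\frac{b'}{1}\Bigr)=1.
\]
So $A\notin U^-U^+U^-U^+U^-$ by Lemma~\ref{L:five}. The same reasoning applies
to the transpose of $A$, whence $A\notin U^+U^-U^+U^-U^+$. Every product of five
elementary matrices lies in one of these two sets.
\end{proof}

In the remaining cases, the bound $5$ of Theorem~\ref{T:2} cannot be lowered
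uniformly, since it is attained for $\Z[1/p]$; see \cite[\S5]{MRS} and
\cite[\S3]{KMR}.

\section{Proof of Theorem \ref{T:1} in positive characteristic}\label{S:p}

\subsection{Main argument}
Let $\Char K>0$, and let $\F_r$ be the field of constants of $K$. We will show
that five factors suffice. The arithmetic is contained in the following
statement.

\begin{prop}\label{P:p}
Let $\fm$ be a nonzero ideal of $\cO_S$, and let $x\in\cO_S$ be prime to $\fm$.
Suppose that $c\in K^\times$ satisfies $v(c)=1$ for some $v\in S$. Then there is
a prime element $\pi\equiv x\pmod{\fm}$ such that $c$ is a unit at $\pi$ and is
congruent modulo $\pi$ to a power of $u$.
\end{prop}

Granting this, let $(a,b)$ be the first row of $A\in\SL_2(\cO_S)$, with
$ab\ne0$, and fix $v\in S$. Since $S$ contains a second valuation, strong
approximation provides $d\in\cO_S$ with
\[
d\equiv1\pmod b\qquad\text{and}\qquad v(d)=v(b)-1.
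\]
Choose $x\in\cO_S$ with $x\equiv a\pmod b$ and $x\equiv1\pmod d$, and apply the
proposition to $\fm=bd\,\cO_S$ and $c=b/d$. We obtain $\pi\in\cO_S$ and $i\in\Z$
such that
\[
\pi\equiv a\pmod b,\qquad du^i\equiv b\pmod\pi,\qquad \pi\equiv1\pmod d.
\]
As $u$ is a unit, $a'=\pi$ and $b'=du^i$ satisfy \eqref{E:cong}. By
Lemma~\ref{L:five}, $A$ is a product of five elementary matrices. \qed

\subsection{Proof of Proposition \ref{P:p}}
We compare two counts of primes of a well-chosen degree.

\step{1}{Many primes lie in the required class.}
Put $H=H_\fm$ and $h=[H:K]$. The field of constants of $H$ is $\F_{r^g}$ for
some $g\mid h$, and $\tau_x$ acts on it by $z\mapsto z^{r^\delta}$ for some
$\delta\ge1$. Set
\[
N=r^\delta-1,\qquad L=K(y),\quad\text{where } y^N=c.
\]
Since $v\in S$ is unramified in $H$, Lemma~\ref{L:Eis}(a) shows that $X^N-c$ is
irreducible over $H$. Let $\sigma\in\Gal(HL/L)$ be as in Lemma~\ref{L:rad}. The
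extensions $L/K$ and $HL/H$ are totally ramified above $v$, so they do not
enlarge the fields of constants.

Let $t>N$ be a prime number with $t\equiv1\pmod h$, and put $n=\delta t$. There
are infinitely many such $t$, and $n\equiv\delta\pmod g$. By (iii), if $t$ is
large then $L$ has at least
\begin{equation}\label{E:good}
\frac1{2h}\cdot\frac{r^n}{n}
\end{equation}
primes $\fP$ of degree $n$ with $(\fP,HL/L)=\sigma$. Also, if $t$ is large then
no prime of degree $n$ lies above an element of $S$, a divisor of $\fm$, or a
zero or pole of $c$.

\step{2}{Few primes are bad for $u$.}
Write $r^n-1=NM$, where
\[
M=1+r^\delta+\dots+r^{\delta(t-1)}.
\]
Then $M\equiv t\pmod N$, so $M$ is prime to $N$. Hence $r^\delta$ has order
exactly $t$ modulo each prime divisor $\ell$ of $M$, which forces $\ell>t$. As
$M<r^{\delta t}$, there are at most $\delta t\log r/\log t$ such divisors, and
therefore
\[
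\sum_{\ell\mid M}\frac1\ell\le\frac{\delta\log r}{\log t}.
\]
Call a nonzero element of a field of order $r^n$ \emph{bad} if it is an
$\ell$-th power for some prime $\ell\mid M$. By the last inequality, $\F_{r^n}$
has at most $r^n\delta\log r/\log t$ bad elements.

Each prime of $L$ of degree $n$ corresponds to $n$ points over $\F_{r^n}$ of the
smooth projective curve with function field $L$. The function $u$ is
nonconstant, so it takes any given value at no more than $D=[L:\F_r(u)]$ points.
Thus the number of primes of degree $n$ at which the residue of $u$ is bad is at
most
\begin{equation}\label{E:bad}
\frac{D\,\delta\log r}{\log t}\cdot\frac{r^n}{n}.
\end{equation}

\step{3}{Choice of $\pi$.}
The numbers $h$, $\delta$ and $D$ do not depend on $t$, so \eqref{E:good}
exceeds \eqref{E:bad} for large $t$. We can therefore find a prime $\fP$ of
degree $n$ with $(\fP,HL/L)=\sigma$ at which the residue $\bar u$ of $u$ is not
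bad. The index of $\langle\bar u\rangle$ in $\F_{r^n}^\times$ is then prime to
$M$, so it divides $N$. In particular, the order of $\bar u$ is at least
$M>r^{n/2}$, and $\bar u$ lies in no proper subfield of $\F_{r^n}$. Since
$u\in K$, the prime $\fp$ of $\cO_S$ below $\fP$ has the same residue field as
$\fP$.

By Lemma~\ref{L:rad}, $\fp$ has a generator $\pi\equiv x\pmod{\fm}$, and $c$ is
an $N$-th power modulo $\fp$. The group $\langle\bar u\rangle$ contains all
nonzero $N$-th powers, because its index divides $N$. Hence it contains the
residue of $c$. \qed

\section{Proof of Theorem \ref{T:1} in characteristic zero}\label{S:0}

\subsection{Main argument}\label{SS:main0}
Now let $K$ be a number field. The counterpart of Proposition~\ref{P:p} is the
following statement, in which the unit $u$ does not appear.

\begin{prop}\label{P:0}
Let $b\in\cO_S$ be a prime element, let $a\in\cO_S$ be prime to $b$, and put
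$\phi=|(\cO_S/b\cO_S)^\times|$. Then there is a generator $q\equiv a\pmod b$ of
a $\Q$-split prime of $\cO_S$ with the following property: for every $k\ge1$
there is a prime element $\pi\equiv b\pmod{q^k}$ such that the order of $q$ in
$(\cO_S/\pi\cO_S)^\times$ is prime to $\phi$.
\end{prop}

Granting this, let $(a,b)$ be the first row of $A\in\SL_2(\cO_S)$, with
$ab\neq0$. By (iv), the residue class of $b$ modulo $a$ contains a prime
element. So after multiplying $A$ on the right by one matrix from $U^+$, we may
assume that $b$ is a prime element. It remains to solve \eqref{E:cong}.

Take $q$ as in the proposition, and identify the completion of $K$ at $q\cO_S$
with $\Q_p$. Then $u^{p-1}$ is a nontrivial element of the group
$1+p\Z_p\simeq\Z_p$. So the closure of $\langle u\rangle$ in $\Z_p^\times$
contains $1+q^k\Z_p$ for some $k\ge1$. Let $\pi$ be the prime element that the
proposition provides for this $k$. Since the order of $q$ modulo $\pi$ is prime
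to $\phi$, it has a positive multiple $m$ with $m\equiv1\pmod\phi$. Since
$b/\pi\in1+q^k\Z_p$, there is $i\in\Z$ with $u^i\equiv b/\pi\pmod{q^m\Z_p}$. Now
\[
q^m\equiv a\pmod b,\qquad \pi u^i\equiv b\pmod{q^m},\qquad
q^m\equiv1\pmod{\pi}.
\]
As $u$ is a unit, $a'=q^m$ and $b'=\pi u^i$ satisfy \eqref{E:cong}. By
Lemma~\ref{L:five}, the original matrix is a product of $5+1=6$ elementary
matrices. \qed

\subsection{Proof of Proposition \ref{P:0}}\label{SS:prop0}
This time we compare two densities.

\step{1}{Choice of $q$.}
Since $b$ is prime, $\phi=|\cO_S/b\cO_S|-1$ is prime to $b$. By (iv), there is a
$\Q$-split prime $\fq=q\cO_S$ not dividing $\phi$ such that
\[
q\equiv a\pmod b\qquad\text{and}\qquad v(q-1)=1\ \text{ for all primes $v$ of
$K$ with } v(\phi)>0.
\]
Note that $b$ is prime to $q$. Fix $k\ge1$, and put $H=H_{\fq^k}$.

\step{2}{If $N$ is a power of $\phi$, then $X^N-q$ is irreducible over $H$.}
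Let $y^N=q$, let $\ell$ be a prime divisor of $N$, and let $\ell^e$ be the
highest power of $\ell$ dividing $N$. A prime $v$ of $K$ above $\ell$ is
different from $\fq$, so it is unramified in $H$. By Lemma~\ref{L:Eis}(b), the
element $y^{N/\ell^e}$ has degree $\ell^e$ over $H$. As this holds for every
$\ell$, the degree $[H(y):H]$ is divisible by $N$.

\step{3}{Choice of $\pi$.}
Choose $j\ge1$ so large that
\begin{equation}\label{E:j}
\sum_{\ell\mid\phi}\frac{[K:\Q]}{\ell^{\,j-1}}<\frac1{[H:K]},
\end{equation}
where $\ell$ runs over the prime divisors of $\phi$. Set
\[
N=\phi^j,\qquad L=K(y),\quad\text{where } y^N=q.
\]
By Step 2, Lemma~\ref{L:rad} applies with $\fm=\fq^k$, $x=b$ and $c=q$. Let
$\sigma$ be the resulting element of $\Gal(HL/L)$. By (ii), the primes $\fP$ of
$L$ with $(\fP,HL/L)=\sigma$ have density $1/[H:K]$.

Let $\ell$ be a prime divisor of $\phi$, and let $\zeta$ be a primitive
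$\ell^j$-th root of unity. The prime $\fq$ is unramified in $K(\zeta)$, so
$X^N-q$ is irreducible over $K(\zeta)$ by Lemma~\ref{L:Eis}(a). Hence
\[
[L(\zeta):L]=[K(\zeta):K]\ge\frac{\ell^{\,j-1}}{[K:\Q]}.
\]
The primes of $L$ whose norm is $\equiv1\pmod{\ell^j}$ split completely in
$L(\zeta)$, so by (ii) their density is at most $[K:\Q]/\ell^{\,j-1}$.

It now follows from \eqref{E:j} that $L$ has a $\Q$-split prime $\fP$, not lying
above $S\cup\{\fq\}$, such that $(\fP,HL/L)=\sigma$ and the norm of $\fP$ is
$\not\equiv1\pmod{\ell^j}$ for each prime $\ell\mid\phi$. The residue field of
$\fP$ is a prime field, so it equals that of the prime $\fp$ of $\cO_S$ below
$\fP$. By Lemma~\ref{L:rad}, $\fp$ has a generator $\pi\equiv b\pmod{q^k}$, and
$q$ is an $N$-th power in $(\cO_S/\fp)^\times$. For each prime $\ell\mid\phi$,
the number $\ell^j$ divides $N$ but does not divide the order of this group.
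Therefore the order of $q$ modulo $\pi$ is prime to $\ell$.

This proves Proposition~\ref{P:0}, and with it Theorem~\ref{T:1}. \qed

\subsection{Conclusion of the proof of Theorem \ref{T:2}}\label{SS:five}
In view of Proposition~\ref{P:six} and Section~\ref{S:p}, it remains to show
that five factors suffice when $K$ is a number field and some $v\in S$ is not
complex. The sixth factor in Subsection~\ref{SS:main0} served only to make $b$
prime. So it is enough to prove Proposition~\ref{P:0} in this case for an
arbitrary $b\ne0$.

In place of Step 1, use (iv) to choose a $\Q$-split prime $\fq=q\cO_S$ not
dividing $2\phi$, with $q\equiv a\pmod b$, such that $v(q)=1$ if $v$ is
nonarchimedean, and $q<0$ in $K_v$ if $v$ is real. Step 3 then goes through
unchanged, once we know that $X^N-q$ is irreducible over $H=H_{\fq^k}$.

If $v$ is nonarchimedean, this is Lemma~\ref{L:Eis}(a). Let $v$ be real. By
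\cite[Ch.~VI, Theorem~9.1]{La}, $X^N-q$ is irreducible over $H$ provided that
$H$ contains no root of $X^4+q/4$ and no root of $X^\ell-q$ for any prime
$\ell$. Since $v$ splits completely in $H$, there is a real embedding of $H$ in
which $q$ is negative. This excludes $X^2-q$. Each of the other polynomials is
Eisenstein at $\fq$, hence irreducible over $K$. If it had a root in the Galois
extension $H$, it would split in $H$. Then $H$ would contain a root of unity of
order greater than $2$, which is impossible for a field with a real embedding.
\qed

\begin{thebibliography}{KMR}

\bibitem[AT]{AT} E.~Artin and J.~Tate, \emph{Class Field Theory}, AMS Chelsea,
Providence, RI, 2009.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the
congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$
$(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[Bil]{Bil} H.~Bilharz, \emph{Primdivisoren mit vorgegebener
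Primitivwurzel}, Math. Ann. \textbf{114} (1937), 476--492.

\bibitem[CK]{CK} D.~Carter and G.~Keller, \emph{Bounded elementary generation of
$\SL_n(\cO)$}, Amer. J. Math. \textbf{105} (1983), 673--687.

\bibitem[CW]{CW} G.~Cooke and P.~J.~Weinberger, \emph{On the construction of
division chains in algebraic number rings, with applications to $\SL_2$}, Comm.
Algebra \textbf{3} (1975), 481--524.

\bibitem[FJ]{FJ} M.~D.~Fried and M.~Jarden, \emph{Field Arithmetic}, 3rd ed.,
Springer, Berlin, 2008.

\bibitem[JZ]{JZ} B.~W.~Jordan and Y.~Zaytman, \emph{On the bounded generation of
arithmetic $\SL_2$}, Proc. Natl. Acad. Sci. USA \textbf{116} (2019),
18880--18882.

\bibitem[KM]{KM} S.~Kim and M.~R.~Murty, \emph{Artin's primitive root conjecture
for function fields revisited}, Finite Fields Appl. \textbf{67} (2020), 101713.

\bibitem[Kub]{Kub} T.~Kubota, \emph{Ein arithmetischer Satz \"uber eine
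Matrizengruppe}, J. Reine Angew. Math. \textbf{222} (1966), 55--57.

\bibitem[KMR]{KMR} B.~\`E.~Kunyavski\u{\i}, D.~W.~Morris and A.~S.~Rapinchuk,
\emph{Bounded elementary generation of $\SL_2$: nearly the end}, arXiv preprint,
June 2026.

\bibitem[La]{La} S.~Lang, \emph{Algebra}, revised 3rd ed., Springer, New York,
2002.

\bibitem[Len]{Len} H.~W.~Lenstra, Jr., \emph{On Artin's conjecture and Euclid's
algorithm in global fields}, Invent. Math. \textbf{42} (1977), 201--224.

\bibitem[MRS]{MRS} A.~V.~Morgan, A.~S.~Rapinchuk and B.~Sury, \emph{Bounded
generation of $\SL_2$ over rings of $S$-integers with infinitely many units},
Algebra Number Theory \textbf{12} (2018), 1949--1974.

\bibitem[Mor]{Mor} D.~W.~Morris, \emph{Bounded generation of $\SL(n,A)$ (after
D.~Carter, G.~Keller, and E.~Paige)}, New York J. Math. \textbf{13} (2007),
383--421.

\bibitem[Neu]{Neu} J.~Neukirch, \emph{Algebraic Number Theory}, Springer,
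Berlin, 1999.

\bibitem[PS]{PS} F.~Pappalardi and I.~Shparlinski, \emph{On Artin's conjecture
over function fields}, Finite Fields Appl. \textbf{1} (1995), 399--404.

\bibitem[Q]{Q} C.~Queen, \emph{Some arithmetic properties of subrings of
function fields over finite fields}, Arch. Math. (Basel) \textbf{26} (1975),
51--56.

\bibitem[Vs]{Vs} M.~Vsemirnov, \emph{Short unitriangular factorizations of
$\SL_2(\Z[1/p])$}, Q. J. Math. \textbf{65} (2014), 279--290.

\end{thebibliography}

\end{document}
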